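\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{obs}[thm]{Observation}
\newtheorem{rmk}[thm]{Remark}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\cA}{\mathcal A}

\title{String tension and glueball masses for lattice Yang--Mills\\ in the large-$N$ limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the string tension, the mass gap and the lowest glueball energies of $\SU(N)$ lattice Yang--Mills theory converge, at rate $N^{-2}$, to those of the planar theory. This holds in every dimension $d\ge3$, on an interval of strong 't~Hooft coupling that does not depend on $N$. For these quantities the large-$N$ limit therefore commutes with the long-distance limit.

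The proof uses the idea, due to Borga, Cao and Shogren-Knaak, of fixing a plaquette assignment and peeling at a location of one's choice. We peel where the surface is one sheet thick. There the master loop equation gives exact factorizations in which $N$ does not appear, and these turn the string tension into the pressure of a gas of walls and the glueball energies into the poles of a renewal equation.
\end{abstract}

\tableofcontents

\section{Introduction}

The large-$N$ limit was proposed by 't~Hooft as a simplification of $\SU(N)$ Yang--Mills theory that retains its physics \cite{tH74,Wit79}. Its central prediction concerns the spectrum: the string tension and the glueball masses should converge as $N\to\infty$, with corrections of order $N^{-2}$. Simulations are extrapolated on this basis \cite{LT01}.

On the lattice, at strong 't~Hooft coupling, Chatterjee \cite{Cha19} and Jafarov \cite{Jaf16} proved that the expectation of each \emph{fixed} Wilson loop converges. Borga, Cao and Shogren-Knaak \cite{BCS24} wrote the limit as a sum over planar surfaces. Spectral quantities are of a different kind. They are exponential rates, read off from loops whose size or separation tends to infinity at fixed $N$, and an additive error of order $N^{-2}$ says nothing about an exponentially small expectation. Nor do the two limits always commute: adjoint loops are expected to obey an area law at $N=\infty$ and a perimeter law at each finite $N$ \cite{GH83}.

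We show that the limits do commute for the string tension and the mass gap. The argument is built on the following notion.

\begin{defn}
An edge is \textbf{thin} for a collection of loops if the collection traverses it exactly once in each direction.
\end{defn}

In \cite{BCS24} the master loop equation is written for a fixed assignment of plaquettes and a freely chosen edge, and is read as one step of a peeling exploration. We apply this idea at finite $N$. At a thin edge only one gluing is possible. By peeling along a ring of thin edges, we split the contribution of a plaquette assignment into two exact factors. Assignments of nearly minimal area have many such rings, so an arbitrarily large surface breaks into small pieces, each of which can be compared with its planar limit.

\begin{rmk}[\textsc{comparison with earlier work}]
We use the scaling \eqref{eq:measure} below.

For fixed $N$, the classical cluster expansion gives an area law and a mass gap \cite{OS78}. It also gives series for the string tension and the masses \cite{Mun81a,Mun81b}, and isolated glueball states \cite{Sch83,Sch84}. Its convergence was proved for $\beta\lesssim N^{-2}$, a window that closes as $N\to\infty$.

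For $\beta$ independent of $N$, a mass gap was obtained in \cite{SZZ23,Nis25} and an area law in \cite{CNS25b}. These are upper bounds on correlations, with rates that depend on $N$. In \cite{CNS25a} an area law for $\mathrm U(N)$ is proved with a rate independent of $N$, but for $\beta\lesssim N^{-1}$.

At $N=\infty$, area-law upper bounds appear in \cite{Cha19,Jaf16} and, for the heat-kernel action, in \cite{Lem26}. The $1/N$ expansion of \cite{CJ16} concerns fixed loops. In two dimensions exact formulas are available \cite{BG18,BCS25}. To our knowledge, no earlier work proves that the string tension or the mass gap converges as $N\to\infty$ in any dimension $d\ge3$.
\end{rmk}

\subsection{Lattice Yang--Mills theory}

Fix $d\ge3$ and $N\ge3$. A \textbf{loop} is a closed walk, considered up to cyclic rotation, and $|\ell|$ is its length. A \textbf{string} $s$ is a finite list of loops, and $|s|$ is their total length. A \textbf{plaquette} is an oriented unit square of $\ZZ^d$. Each oriented edge carries a matrix $U_e\in\SU(N)$, with $U_{e^{-1}}=U_e^{-1}$. We write $U_\ell$ for the ordered product along $\ell$, and $\tr=N^{-1}\Tr$. In a finite box $\Lambda$ the Yang--Mills measure is proportional to
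\begin{equation}\label{eq:measure}
\exp\Big(N\beta\sum_{p\subset\Lambda}\Tr U_p\Big)\,dU,
\end{equation}
where $dU$ is product Haar measure and both orientations of each square occur in the sum.

Expectations are taken in the limit $\Lambda\uparrow\ZZ^d$, and the index $N=\infty$ denotes a further limit $N\to\infty$. For small $\beta$ both limits exist, by \eqref{eq:series} below.

Let $W_N(R,T)$ be the expectation of $\tr U_\ell$ when $\ell$ bounds an $R\times T$ rectangle in a coordinate plane. The \textbf{string tension} is
\[
\sigma_N=-\lim_{R,T\to\infty}\frac{\log W_N(R,T)}{RT}.
\]
Now regard the first coordinate as time. For a loop $\ell$ in $\ZZ^{d-1}$, called a \textbf{spatial loop}, let $\ell_{t,x}$ be its copy at time $t$, translated by $x\in\ZZ^{d-1}$. Set
\[
G_N(t,x;\ell,\ell')=\Cov\big(\Tr U_{\ell_{0,0}},\Tr U_{\ell'_{t,x}}^{-1}\big),\qquad
\widehat G_N(t,k;\ell,\ell')=\sum_x e^{ik\cdot x}G_N(t,x;\ell,\ell'),
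\]
with the covariance bilinear. The \textbf{mass gap} $m_N$ is the supremum of those $m$ for which $G_N(t,0;\ell,\ell')=O(e^{-mt})$ for all spatial loops $\ell,\ell'$.

\subsection{Informal statement of the main result}

\begin{thm}[\textsc{the large-$N$ and long-distance limits commute, informal statement}]
There is $\beta_0(d)>0$ such that, for $0<\beta<\beta_0(d)$,
\[
\sigma_N=\sigma_\infty+O(N^{-2}),\qquad m_N=m_\infty+O(N^{-2}).
\]
The function $\sigma_N+\log\beta$ is analytic in a disc that does not depend on $N$. The lowest glueball energies form isolated bands, which also converge at rate $N^{-2}$.
\end{thm}

The precise versions are Theorems \ref{thm:tension} and \ref{thm:glue}. We note three further consequences.
\begin{enumerate}
\item The area law holds with matching upper and lower bounds, up to a perimeter term that is uniform in $N$.
\item The planar approximation is accurate in \emph{ratio} for all rectangles of area $o(N^2)$.
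\item The tension $\sigma_\infty$ is given by a convergent expansion whose coefficients are polynomials in the signed Catalan surface sums of \cite{BCS24}.
\end{enumerate}
All statements concern the lattice theory at strong coupling. We prove nothing about the continuum limit.

\section{Background}

Throughout, $C$ and $c$ are positive constants that depend only on $d$ and may change from line to line. The constant $\beta_0=\beta_0(d)$ is decreased finitely many times.

\subsection{Plaquette assignments and connected coefficients}

For loops $\gamma_1,\dots,\gamma_k$ in any graph whose edges carry independent Haar matrices, set
\[
[\gamma_1,\dots,\gamma_k]=N^{k-2}\,\kappa(\Tr U_{\gamma_1},\dots,\Tr U_{\gamma_k}),
\]
where $\kappa$ is the joint cumulant. This bracket is unchanged when a backtrack $ee^{-1}$ is erased. It is also unchanged when all loops are reversed, since Haar measure is invariant under complex conjugation. In particular it is real.

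A \textbf{plaquette assignment} is a finitely supported function $K$ from plaquettes to $\{0,1,2,\dots\}$. We identify it with the string containing $K(p)$ copies of each $p$. By exception, $|K|=\sum_pK(p)$ denotes its number of plaquettes, and we put $K!=\prod_pK(p)!$. For a nonempty string $s$ define
\begin{equation}\label{eq:coef}
\phi_N^K(s)=[s,K]/K!.
\end{equation}
If each plaquette in \eqref{eq:measure} has its own coupling $\beta_p$, then $\phi_N^K(\ell)$ is the coefficient of $\prod_p\beta_p^{K(p)}$ in the expectation of $\tr U_\ell$. Likewise $\phi_N^K(\ell,\ell')$ is the coefficient in $\Cov(\Tr U_\ell,\Tr U_{\ell'})$.

\subsection{Planar surface sums}\label{sec:planar}

Mark an edge $e$ of a loop $\ell$. A second passage of $\ell$ through $e^{\pm1}$ defines a \textbf{splitting} $(\ell_1,\ell_2)$ with a sign $\epsilon$:
\[
e\pi_1e\pi_2\mapsto(e\pi_1,e\pi_2),\quad\epsilon=1;\qquad\qquad e\pi_1e^{-1}\pi_2\mapsto(\pi_1,\pi_2),\quad\epsilon=-1.
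\]
A passage of another loop $\gamma$ through $e^{\epsilon}$ defines a \textbf{merger} $\ell\gamma$ of sign $\epsilon$. Here $\ell$ is rooted so as to start with $e$, and $\gamma$ is rooted so as to start with that passage if $\epsilon=1$ and to end with it if $\epsilon=-1$.

Let $w^K(\ell)$ be the sum, over the non-separable planar embedded maps of \cite{BCS24} with boundary $\ell$ and assignment $K$, of their signed Catalan weights. We omit the factor $\beta^{|K|}$. By \cite[Theorem 3.6 and Lemma 4.2]{BCS24}, these numbers are invariant under backtrack erasure, and for nonempty $\ell$
\begin{equation}\label{eq:bcs}
w^K(\ell)=-\sum_{\text{splittings}}\epsilon\sum_{K_1+K_2=K}w^{K_1}(\ell_1)w^{K_2}(\ell_2)-\sum_{\text{mergers with }p,\ K(p)\ge1}\epsilon\, w^{K-p}(\ell p),
\end{equation}
with $w^K(\emptyset)=\mathbf 1_{K=0}$. These properties determine $w^K(\ell)$, by induction first on $|K|$ and then on $|\ell|$.

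\subsection{Polymer expansions}

A \textbf{polymer} is a finite nonempty subset of $\ZZ^2$ that is connected for nearest-neighbor adjacency. We use the following form of the theorem of Koteck\'y and Preiss \cite{KP86}, in which $\psi(Y)$ is the total weight of the clusters with union $Y$.

\begin{thm}[\textsc{cluster expansion}]\label{thm:KP}
There is $\varepsilon_0>0$ such that complex weights with $|\zeta(A)|\le\varepsilon_0^{|A|}$ determine numbers $\psi(Y)$, indexed by polymers, with these properties.
\begin{enumerate}[(i)]
\item $\psi(Y)$ is a holomorphic function of $(\zeta(A))_{A\subset Y}$ with real Taylor coefficients. It is covariant under translations and vanishes when these weights vanish.
\item $\sum_{Y\ni v}|\psi(Y)|\le1$ for every $v\in\ZZ^2$.
\item If every polymer of nonzero weight meets a fixed finite set, then
\[
\sum_{X\subset\ZZ^2\text{ finite}}\ \prod_{A\text{ component of }X}\zeta(A)=\exp\sum_Y\psi(Y).
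\]
\end{enumerate}
\end{thm}

\section{Main results and open problems}

\subsection{The string tension in the large-$N$ limit}

\begin{thm}[\textsc{string tension}]\label{thm:tension}
For each $N\in\{3,4,\dots,\infty\}$ there is a holomorphic function $s_N$ on $\{|\beta|<\beta_0\}$, with $s_N(0)=0$ and $|s_N|\le1$, for which the following holds. If $0<\beta<\beta_0$ and $R,T\ge1$, then $W_N(R,T)>0$ and
\begin{equation}\label{eq:area}
\big|\log W_N(R,T)-RT\big(\log\beta+s_N(\beta)\big)\big|\le5(R+T).
\end{equation}
Hence $\sigma_N=-\log\beta-s_N(\beta)$. Moreover,
\begin{equation}\label{eq:tensionrate}
|\sigma_N-\sigma_\infty|\le\frac2{N^2},\qquad\Big|\log\frac{W_N(R,T)}{W_\infty(R,T)}\Big|\le\frac{8RT}{N^2}.
\end{equation}
\end{thm}

\subsection{Glueball energies in the large-$N$ limit}

Let $\mathcal O$ be a set of representatives of the spatial plaquettes modulo translations. It has $q=(d-1)(d-2)$ elements.

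\begin{thm}[\textsc{glueball bands and mass gap}]\label{thm:glue}
Let $N\in\{3,4,\dots,\infty\}$ and $0<\beta<\beta_0$. There are continuous real functions $E_{N,1}\le\dots\le E_{N,q}$ of $k\in[-\pi,\pi]^{d-1}$, and amplitudes $a_{N,i}(\ell,k)$, with the following properties.
\begin{enumerate}[(a)]
\item $|E_{N,i}(k)+4\log\beta|\le C\beta$, $\;|a_{N,i}(\ell,k)|\le C^{|\ell|}$, and $\sum_{p\in\mathcal O}|a_{N,i}(p,k)|^2\ge\frac12$.
\item For all nonempty spatial loops $\ell,\ell'$ and all $t\ge1$,
\[
\Big|\widehat G_N(t,k;\ell,\ell')-\sum_{i=1}^qa_{N,i}(\ell,k)\overline{a_{N,i}(\ell',k)}\,e^{-tE_{N,i}(k)}\Big|\le C^{|\ell|+|\ell'|}(C\beta)^{5t}.
\]
\item $m_N=\min_kE_{N,1}(k)$.
\item $|E_{N,i}(k)-E_{\infty,i}(k)|\le CN^{-2}$ and $|m_N-m_\infty|\le CN^{-2}$.
\end{enumerate}
\end{thm}

Thus the $q$ bands lie near $4\log(1/\beta)$, and everything else seen by Wilson loops lies above $5\log(1/\beta)-C$, uniformly in $N$.

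\subsection{Open problems}

\begin{enumerate}
\item Prove the same theorems for $\mathrm U(N)$. Sections \ref{sec:walls} and \ref{sec:tubes} would be unchanged, but Section \ref{sec:complex} uses the curvature of $\SU(N)$.
\item Locate the first positive singularity of $s_\infty$. Is it a roughening transition?
\item Determine the large-$N$ behavior of the tension in representations built from two or more fundamental ones. There the dominant surfaces have no thin edges.
\end{enumerate}

Section \ref{sec:tools} presents our two tools. Sections \ref{sec:walls} and \ref{sec:tubes} prove Theorems \ref{thm:tension} and \ref{thm:glue}, assuming Proposition \ref{prop:bound}. That proposition is proved in Section \ref{sec:bound}.

\section{Two tools: peeling thin edges and uniform coefficient bounds}\label{sec:tools}

\subsection{Peeling thin edges}

A string is \textbf{connected} if it cannot be divided into two nonempty strings that have no edge in common. Its \textbf{flux} through $e$ is the number of passages through $e$ minus the number through $e^{-1}$. The identities in part (b) below are the master loop equation, for connected coefficients, at a thin edge.

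\begin{lem}[\textsc{one peeling step}]\label{lem:peel}
Let $3\le N<\infty$.
\begin{enumerate}[(a)]
\item $[\Gamma]=0$ unless the string $\Gamma$ is connected and all its fluxes are divisible by $N$.
\item If $e$ is thin for the string on the left-hand side, then
\begin{align}
[e\pi_1,e^{-1}\pi_2,\Gamma]&=[\pi_1\pi_2,\Gamma],\label{eq:merge}\\
[e\pi_1e^{-1}\pi_2,\Gamma]&=\sum_{\Gamma_1\sqcup\Gamma_2=\Gamma}[\pi_1,\Gamma_1][\pi_2,\Gamma_2]+N^{-2}[\pi_1,\pi_2,\Gamma].\label{eq:split}
\end{align}
\end{enumerate}
\end{lem}

\begin{proof}
A joint cumulant of two nonempty independent families vanishes. Multiplying $U_e$ by $\omega=e^{2\pi i/N}$ preserves Haar measure and multiplies $[\Gamma]$ by $\omega^{\text{flux}}$. This proves (a).

For (b), recall the formula for cumulants of products,
\[
\kappa(XY,\Gamma)=\kappa(X,Y,\Gamma)+\sum_{\Gamma_1\sqcup\Gamma_2=\Gamma}\kappa(X,\Gamma_1)\kappa(Y,\Gamma_2),
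\]
and the Schur orthogonality relations
\[
\int\Tr(UA)\Tr(U^{-1}B)\,dU=\tfrac1N\Tr(AB),\qquad\int\Tr(UAU^{-1}B)\,dU=\tfrac1N\Tr A\Tr B.
\]
Since $\Gamma$ does not use $e$, we may integrate over $U_e$ in the remaining argument of a cumulant. For \eqref{eq:merge}, take $X=\Tr U_{e\pi_1}$ and $Y=\Tr U_{e^{-1}\pi_2}$. The sum in the product formula vanishes by (a), and we integrate $XY$. For \eqref{eq:split}, integrate first, and then use the product formula with $X=\Tr U_{\pi_1}$ and $Y=\Tr U_{\pi_2}$. The normalization of the bracket accounts for the powers of $N$.
\end{proof}

\begin{lem}[\textsc{cutting along a thin ring}]\label{lem:cut}
Let $c_1,\dots,c_m$ be distinct edges, with $c_{m+1}=c_1$, and divide the other edges into inner and outer ones. Let $f_i=c_i\alpha_ic_{i+1}^{-1}\omega_i$, where the walk $\alpha_i$ uses only inner edges and $\omega_i$ only outer edges. If $\Gamma_{\rm in}$ uses only inner edges and $\Gamma_{\rm out}$ only outer edges, then
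\[
[f_1,\dots,f_m,\Gamma_{\rm in},\Gamma_{\rm out}]=[\alpha_1\cdots\alpha_m,\Gamma_{\rm in}]\;[\omega_m\cdots\omega_1,\Gamma_{\rm out}].
\]
\end{lem}

\begin{proof}
Each $c_i$ is thin. Applying \eqref{eq:merge} at $c_2,\dots,c_m$ replaces the $f_i$ by the single loop $c_1\alpha_1\cdots\alpha_mc_1^{-1}\omega_m\cdots\omega_1$. Now apply \eqref{eq:split} at $c_1$. By Lemma \ref{lem:peel}(a), the $N^{-2}$ term vanishes, and so does every product except the one with $\Gamma_1=\Gamma_{\rm in}$.
\end{proof}

\subsection{Uniform coefficient bounds}

For a quantity $F_N$ defined for $3\le N\le\infty$, we write $F\prec M$ if
\[
|F_N|\le M\quad\text{and}\quad|F_N-F_\infty|\le MN^{-2}\qquad\text{for all }N.
\]

\begin{prop}[\textsc{uniform coefficient bounds}]\label{prop:bound}
Let $s$ be a string of $n\ge1$ loops in a simple bipartite graph containing $\ZZ^d$. Suppose that it traverses each edge at most $r\ge1$ times. Then $\phi_\infty^K(s)=\lim_N\phi_N^K(s)$ exists, and
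\[
\phi^K(s)\prec r^n\,C^{\,n+|s|+|K|}.
\]
For loops $\ell$ in $\ZZ^d$ we have $\phi_\infty^K(\ell)=w^K(\ell)$. For $|\beta|<\beta_0$, the finite-volume expectations and covariances of Wilson loops equal the sums of their Taylor series.
\end{prop}

We combine this with a standard count.

\begin{obs}\label{obs:count}
In a graph of degree at most $2d+2$, at most $C^m$ connected subgraphs with at most $m$ edges contain a given vertex. Each of them supports at most $C^{m+j}$ plaquette assignments with $|K|=j$.
\end{obs}

Only connected strings have nonzero coefficients. So for $|\beta|<\beta_0$ the Taylor series converge absolutely, uniformly in $\Lambda$ and $N$. Dominated convergence gives, for $3\le N\le\infty$,
\begin{equation}\label{eq:series}
W_N(R,T)=\sum_K\phi_N^K(\ell)\beta^{|K|},\qquad G_N(t,x;\ell,\ell')=\sum_K\phi^K_N\big(\ell_{0,0},(\ell'_{t,x})^{-1}\big)\beta^{|K|},
\end{equation}
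where in the first formula $\ell$ bounds the rectangle. Identities between coefficients will be proved for finite $N$, and they pass to $N=\infty$. We omit $N$ from the notation when possible.

\section{The string tension as a sum over walls}\label{sec:walls}

We adapt Dobrushin's decomposition of an interface into walls \cite{Dob72} to plaquette assignments.

\subsection{Walls}

Write $\ZZ^d=\ZZ^2\times\ZZ^{d-2}$. The \textbf{shadow} of an edge or a plaquette is the projection of its vertex set to $\ZZ^2$. A plaquette is \textbf{horizontal} if its shadow has four points, and its $\ZZ^{d-2}$ coordinate is then its \textbf{height}. Unit squares of $\ZZ^2$ are called \textbf{tiles}.

Let $Q$ be a closed $R\times T$ rectangle, and let $\ell$ be its clockwise boundary at height $0$. Let $K_0$ consist of one counterclockwise plaquette at height $0$ over each tile of $Q$.

\begin{defn}
A vertex $v\in\ZZ^2$ is \textbf{flat} for $K$ if the plaquettes of $K$ whose shadow contains $v$ are exactly the following: one counterclockwise horizontal plaquette over each tile of $Q$ with corner $v$. These must have a common height, equal to $0$ if $v\in\partial Q$. The finite set of non-flat vertices is denoted $X(K)$, and its components are the \textbf{walls} of $K$. The \textbf{excess} of $K$ is $x(K)=|K|-RT$.
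\end{defn}

In particular, a vertex outside $Q$ is flat when it lies in no shadow. For a finite set $X\subset\ZZ^2$, let
\[
\zeta(X)=\sum_{K:\,X(K)=X}\phi^K(\ell)\,\beta^{x(K)}.
\]

\begin{lem}[\textsc{factorization over walls}]\label{lem:factor}
$\zeta(\emptyset)=1$, and $\zeta(X)$ is the product of $\zeta(A)$ over the components $A$ of $X$.
\end{lem}

\begin{lem}[\textsc{weight of a wall}]\label{lem:wall}
For every polymer $A$, the weight $\zeta(A)$ is holomorphic in $|\beta|<\beta_0$ and satisfies $\zeta(A)\prec(C|\beta|)^{|A|/4}$, uniformly in $Q$. It vanishes if $A\cap Q=\emptyset$. If $A$ lies in the interior of $Q$, it equals a translation-invariant weight $\zeta^{\rm b}(A)$ that does not depend on $Q$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:tension} assuming Lemmas \ref{lem:factor} and \ref{lem:wall}]
Choose $\beta_0$ so that $2(C\beta_0)^{1/4}\le\varepsilon_0$. Let $\psi$ and $\psi^{\rm b}$ be given by Theorem \ref{thm:KP} for $\zeta$ and $\zeta^{\rm b}$. By \eqref{eq:series} and Lemma \ref{lem:factor},
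\[
W_N(R,T)=\beta^{RT}\exp\sum_Y\psi(Y).
\]
This is positive for $\beta>0$. Define
\[
s_N(\beta)=\sum_{Y\ni0}\frac{\psi^{\rm b}(Y)}{|Y|}.
\]
This function is holomorphic, is bounded by $1$, and vanishes at $0$.

We have $\psi(Y)=0$ if $Y$ misses $Q$, and $\psi(Y)=\psi^{\rm b}(Y)$ if $Y$ lies in the interior $Q^\circ$. Every other polymer contains one of the $2(R+T)$ vertices of $\partial Q$. Also
\[
(R-1)(T-1)\,s_N=\sum_Y\psi^{\rm b}(Y)\,\frac{|Y\cap Q^\circ|}{|Y|}.
\]
By Theorem \ref{thm:KP}(ii), this differs from $\sum_Y\psi(Y)$ by at most $4(R+T)$. That proves \eqref{eq:area}.

For \eqref{eq:tensionrate}, consider the weights $\zeta_\infty+\tau N^2(\zeta_N-\zeta_\infty)$ with $\tau\in\mathbb C$ and $|\tau|\le1$, and their bulk analogues. They satisfy the hypothesis of Theorem \ref{thm:KP}. The resulting values of $s$ and of $\sum_Y\psi(Y)$ are holomorphic in $\tau$. They are bounded by $1$ and by $(R+1)(T+1)\le4RT$, respectively. Compare $\tau=N^{-2}$ with $\tau=0$ using the Schwarz lemma.
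\end{proof}

\subsection{Closing the surface}

Walls may touch $\partial Q$ or extend beyond it. To treat them like the others, we replace $\ell$ by an auxiliary sheet.

Given $K$, take a box $B\subset\ZZ^2$ whose interior contains $Q$ and all shadows of $K$. Regard the exterior of $B$ as one more tile, so that the tiles cover a sphere. Enlarge $\ZZ^d$ by a \textbf{ghost} copy of each vertex and edge of $B$ that is not in $Q$, attached along $\partial Q$ at height $0$. Ghost edges carry new independent Haar matrices. The enlarged graph is simple and bipartite, with degree at most $2d+2$.

Each tile outside $Q$ now has a ghost loop running around it, with the tile on its left. We assign height $0$ to these loops, and call the string they form $\Gamma_{\rm gh}$.

\begin{obs}[\textsc{peeling a face}]\label{obs:face}
Let $F$ be a face of a connected subgraph $\cA$ of $B$. Suppose that a string contains one lift of the boundary of each tile in $F$. Suppose also that, over every edge inside $F$, the lifts of the two adjacent tiles share a thin edge. Then these loops can be replaced by the lifted boundary walk of $F$ without changing the bracket.

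Indeed, apply \eqref{eq:merge} along a spanning tree of the tiles of $F$. The edges that remain inside $F$ do not disconnect $F$. They therefore form trees, each attached to $\cA$ at one vertex, and they are erased as backtracks.
\end{obs}

Taking $\cA=\partial Q$ and its two faces in turn gives
\begin{equation}\label{eq:ghost}
[\ell,K]=[\Gamma_{\rm gh},K],\qquad\phi^{K_0}(\ell)=[\ell,\ell^{-1}]=1.
\end{equation}
The definition of flatness gives two properties of the string $(\Gamma_{\rm gh},K)$.
\begin{itemize}
\item[(P1)] A tile with a flat corner carries exactly one loop, either a plaquette or a ghost. It therefore has a well-defined height.
\item[(P2)] Over an edge of $B$ with a flat endpoint, the string uses exactly one edge. That edge is thin and is shared by the loops of the two adjacent tiles, which have equal heights.
\end{itemize}

\subsection{Proofs of the two lemmas}

\begin{proof}[Proof of Lemma \ref{lem:factor}]
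If $X(K)=\emptyset$ then $K=K_0$, so $\zeta(\emptyset)=1$ by \eqref{eq:ghost}.

Suppose that $X$ has at least two components. Let $A$ be one of them, and let $H$ be a component of $\ZZ^2\setminus A$ that meets $X$. Both $H$ and its complement are connected, and exactly one of them is finite. Call that one the inside and the other the outside. This divides $X$ into nonempty unions of components $X_{\rm in}$ and $X_{\rm out}$. By induction, it suffices to show that $\zeta(X)=\zeta(X_{\rm in})\zeta(X_{\rm out})$.

By planar duality, the edges between the inside and the outside are crossed by a simple circuit of tiles. Each such edge joins $A$ to a vertex that is not in $X$. Let $X(K)=X$. By (P2), the tiles of the circuit have a common height $h$. If $h\ne0$, they all belong to $Q$, and then all inside vertices are interior to $Q$. Define two assignments:
\begin{itemize}
\item $K'$ keeps the plaquettes of $K$ whose shadow is entirely outside. Over each tile of $Q$ with an inside corner, it has one counterclockwise plaquette at height $h$.
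\item $K''$ keeps the plaquettes of $K$ whose shadow is entirely inside, translated by $-h$. Over each tile of $Q$ with an outside corner, it agrees with $K_0$.
\end{itemize}
Then $X(K')=X_{\rm out}$, $X(K'')=X_{\rm in}$ and $x(K)=x(K')+x(K'')$.

The map $K\mapsto(K',K'')$ is a bijection onto the pairs with these sets of non-flat vertices. Indeed, in any such $K'$ the inside is flat and connected, so the tiles touching it have a common height $h$. In any such $K''$ the outside is flat, connected and unbounded, so the tiles touching it have height $0$. We recover $K$ by translating the inside part of $K''$ by $h$ and inserting it into $K'$.

Now use \eqref{eq:ghost}, with one box $B$ for all the assignments involved, and apply Lemma \ref{lem:cut} to the loops over the circuit. Plaquettes over the circuit have multiplicity one, so the factorials in \eqref{eq:coef} split as well. We obtain $\phi^K(\ell)=I(K)O(K)$, where $I$ depends only on the inside part and $O$ only on the outside part. When $h\neq 0$ the inside part contains no ghost edges, so $I$ is invariant under the translation. Hence
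\[
\phi^{K'}(\ell)\,\phi^{K''}(\ell)=I(K_0)O(K)\cdot I(K)O(K_0)=\phi^K(\ell)\,\phi^{K_0}(\ell)=\phi^K(\ell).
\]
Summing over $K$ completes the proof.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:wall}]
Consider $K$ with $X(K)=A$ and $\phi_N^K(\ell)\ne0$ for some finite $N$. Write $x=x(K)$.

\medskip\noindent\textbf{Step 1: the excess controls the wall.}
Let $n(f)$ be the number of horizontal plaquettes over the tile $f$, and let $\nu(f)$ be their number counted with orientation. Sum the flux condition of Lemma \ref{lem:peel}(a) over all lifts of an edge of $\ZZ^2$. Non-horizontal plaquettes contribute zero, so $\nu-\mathbf 1_Q$ is constant modulo $N$. It has finite support, so $\nu\equiv\mathbf 1_Q\pmod N$. Thus
\[
x=\#\{\text{non-horizontal plaquettes}\}+\sum_f\big(n(f)-\mathbf 1_Q(f)\big)
\]
is a sum of nonnegative terms.

Suppose that $v$ lies in the shadow of no non-horizontal plaquette, and that $n=\mathbf 1_Q$ on its four tiles. The plaquettes around $v$ are counterclockwise, because $N\ge3$. No edge can be traversed exactly once. So adjacent plaquettes around $v$ have equal heights, and those next to $\partial Q$ have height $0$. Hence $v$ is flat. Each unit of excess therefore accounts for at most four vertices of $A$, and
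\begin{equation}\label{eq:excess}
|A|\le4x.
\end{equation}

\noindent\textbf{Step 2: peeling everything except the wall.}
Let $\cA$ be the subgraph induced by $A$. Call a tile \emph{full} if its four corners are in $A$. A full tile is a face of $\cA$. In every other face $F$, all interior edges have a flat endpoint. By (P1) and (P2), the tiles of $F$ have a common height $h_F$, and Observation \ref{obs:face} applies to $F$. Therefore
\begin{equation}\label{eq:reduced}
\phi^K(\ell)=\phi^{K_A}(s).
\end{equation}
Here $K_A$ consists of the plaquettes of $K$ with shadow in $A$. The string $s$ consists of the lifted boundary walks of the non-full faces, together with the ghost loops of the full tiles outside $Q$.

Each oriented edge of $\cA$ is used at most once by $s$. So $|s|\le4|A|\le16x$, and $s$ has at most $|s|+1$ loops. There are at most $|A|$ full tiles, so $|K_A|\le x+|A|\le5x$. Proposition \ref{prop:bound} with $r=2$ gives $\phi^K(\ell)\prec C^x$.

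\medskip\noindent\textbf{Step 3: counting.}
The string $(s,K_A)$ is connected. It contains the boundary walk of the outer face, which has height $0$ and is determined by $A$ and $Q$. Its edges thus form a connected subgraph with at most $36x$ edges through a prescribed vertex. The assignment $K$ is determined by $K_A$ and the heights $h_F$, and these heights are determined by the set of oriented edges used by $s$. By Observation \ref{obs:count}, at most $C^x$ assignments of excess $x$ contribute. With \eqref{eq:excess}, we get
\[
\zeta(A)\prec\sum_{x\ge|A|/4}(C|\beta|)^x\le(C'|\beta|)^{|A|/4}
\]
for a larger constant $C'$ depending only on $d$.

\medskip\noindent\textbf{Step 4: dependence on $Q$.}
If $A$ misses $Q$, then $K_A$ is nonempty and shares no edge with the rest of $(\ell,K)$. So the coefficient vanishes.

If $A\subset Q^\circ$, no ghost edge occurs in \eqref{eq:reduced}. The assignments are then parametrized by $K_A$ and by the heights of the bounded non-full faces, subject to no vertex of $A$ being flat. Their excess is $|K_A|$ minus the number of full tiles. None of this depends on $Q$, and all of it is covariant under translations.
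\end{proof}

\section{Glueball energies as sums over tubes}\label{sec:tubes}

We now apply Lemma \ref{lem:cut} along the time direction. Decompositions into irreducible pieces go back to the fixed-$N$ analyses in \cite{Sch83,BF85}. Here we perform one on the coefficients $\phi^K$.

\subsection{The renewal equation}

By \textbf{slab} $j$ of $K$ we mean the plaquettes of $K$ that have vertices at both times $j-1$ and $j$. Each of them lies over an edge of $\ZZ^{d-1}$. We abbreviate $\ell_{t,0}$ to $\ell_t$.

\begin{lem}[\textsc{thin slabs}]\label{lem:slab}
Let $\ell,\ell'$ be spatial loops, and suppose that $\phi_N^K(\ell_0,(\ell'_t)^{-1})\ne0$. Then each slab $j\in\{1,\dots,t\}$ has at least four plaquettes. If it has exactly four, they form a coherently oriented tube over a spatial plaquette $p$, and
\[
\phi^K\big(\ell_0,(\ell'_t)^{-1}\big)=\phi^{K_-}\big(\ell_0,p_{j-1}^{-1}\big)\;\phi^{K_+}\big(p_j,(\ell'_t)^{-1}\big),
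\]
where $K_-$ and $K_+$ are the parts of $K$ before and after the slab. This identity holds for every $K$ whose slab $j$ is such a tube.
\end{lem}

\begin{proof}
The slab is nonempty, by connectedness. Suppose that the spatial edges under it form a forest. Order these edges away from a root in each tree. Each square of the slab then contains a time-like edge that occurs in no earlier square. Conditionally on all edge variables other than the time-like ones of this slab, the holonomies of these squares are therefore independent and Haar distributed. So the traces in the slab are independent of all other traces in the string, and the cumulant vanishes.

The edges under the slab must therefore contain a cycle, which has length at least four. If the slab has exactly four plaquettes, the cycle is a unit square, and each of its four time-like edges is traversed twice. Since $N\ge3$, the two passages are in opposite directions. Lemma \ref{lem:cut}, applied to these four edges, gives the identity.
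\end{proof}

For $j\ge0$ and a time interval $J\supset[0,j]$, define the \textbf{irreducible kernel}
\[
I_j^J(\gamma,\gamma')=\sum_K\phi^K\big(\gamma_0,(\gamma'_j)^{-1}\big)\,\beta^{|K|-4j}.
\]
The sum is over $K$ supported in $J\times\ZZ^{d-1}$ with at least five plaquettes in each of the slabs $1,\dots,j$. Let
\[
\widehat I_j^J(\gamma,\gamma')=\sum_xe^{ik\cdot x}I_j^J(\gamma,\gamma'+x).
\]
By connectedness and Observation \ref{obs:count}, at most $C^{|\gamma|+|\gamma'|+n}$ pairs $(K,x)$ with $|K|=n$ contribute. Since $n\ge5j$, Proposition \ref{prop:bound} gives
\begin{equation}\label{eq:irr}
\widehat I_j^J(\gamma,\gamma')\prec C^{|\gamma|+|\gamma'|}\sum_{n\ge5j}C^n\beta^{n-4j}\le C^{|\gamma|+|\gamma'|}(C\beta)^j.
\end{equation}
These series converge uniformly in $k$. For spatial plaquettes we have $[p,(p')^{-1}]=\mathbf 1_{p=p'}$, so
\begin{equation}\label{eq:irr0}
\widehat I_0^J(p,p')=\mathbf 1_{p=p'}+O(\beta),\qquad p,p'\in\mathcal O.
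\end{equation}

Define a $q\times q$ matrix, a row vector, a column vector and a scalar by
\begin{align*}
M(z)_{pp'}&=\sum_{j\ge0}z^j\widehat I_j^{[0,j]}(p,p'),& a_\ell(z)_p&=\sum_{j\ge0}z^j\widehat I_j^{(-\infty,j]}(\ell,p),\\
b_{\ell'}(z)_p&=\sum_{j\ge0}z^j\widehat I_j^{[0,\infty)}(p,\ell'),& F(z)&=\sum_{j\ge0}z^j\widehat I_j^{\,\mathbb R}(\ell,\ell').
\end{align*}
Reflect time and reverse all loops. This shows that, for real $z$, the matrix $M(z)$ is Hermitian and $b_{\ell'}(z)=a_{\ell'}(z)^*$.

In \eqref{eq:series}, cut each $K$ at all of its tubes among the slabs $1,\dots,t$. Each tube has four plaquettes and lasts one unit of time. Lemma \ref{lem:slab} then gives, for small $|z|$,
\begin{equation}\label{eq:renewal}
\sum_{t\ge0}z^t\beta^{-4t}\,\widehat G(t,k;\ell,\ell')=F(z)+z\,a_\ell(z)\big(1-zM(z)\big)^{-1}b_{\ell'}(z).
\end{equation}

\subsection{Proof of Theorem \ref{thm:glue}}

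Let $\rho=c/\beta$, with $c$ small, and decrease $\beta_0$ so that $\rho\ge4$. By \eqref{eq:irr} and \eqref{eq:irr0}, the functions $M,a_\ell,b_{\ell'},F$ are holomorphic near $\{|z|\le\rho\}$. On this disc $a_\ell$, $b_{\ell'}$ and $F$ are bounded by $C^{|\ell|}$, $C^{|\ell'|}$ and $C^{|\ell|+|\ell'|}$ respectively, and
\[
\|M(z)-1\|\le C\beta(1+|z|)\le\tfrac14.
\]
Put $D(z)=zM(z)$. For $|z|\le2$ we have $\|D'(z)-1\|\le C\beta\le\frac14$.

\medskip\noindent\textbf{The poles are real.}
Suppose that $D(z)v=v$, with $\|v\|=1$ and $|z|\le\rho$. Then $|z|\le\frac43$, and hence $|z-1|\le C\beta$. The function $g(y)=v^*D(y)v$ is real on the real axis, and $\re g'\ge\frac34$ on $\{|y|\le2\}$. Thus $\im g(z)=0$ forces $\im z=0$.

\medskip\noindent\textbf{The energies.}
For $z\in[\frac12,\frac32]$, let $\mu_1(z)\ge\dots\ge\mu_q(z)$ be the eigenvalues of $D(z)$. By Weyl's inequality, each is increasing, with difference quotients in $[\frac34,\frac54]$. So $\mu_i$ equals $1$ at a unique point $z_i=1+O(\beta)$, which is continuous in $k$. Set
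\[
E_{N,i}(k)=-4\log\beta+\log z_i.
\]
By \eqref{eq:irr}, $\|D_N-D_\infty\|\le CN^{-2}$ on this interval. Weyl's inequality now gives $|E_{N,i}-E_{\infty,i}|\le CN^{-2}$.

\medskip\noindent\textbf{The amplitudes.}
By Rellich's theorem \cite[Section II.6]{Kat66}, the eigenvalues of $D(z)$ and an orthonormal eigenbasis can be chosen analytic near each real point. Hence the poles of $(1-D(z))^{-1}$ are simple, and the sum of their principal parts is
\[
\sum_{i=1}^q\frac{v_iv_i^*}{\lambda_i\,(z_i-z)},
\]
with unit vectors $v_i$ and slopes $\lambda_i\in[\frac34,\frac54]$. Define $a_{N,i}(\ell,k)=\lambda_i^{-1/2}a_\ell(z_i)v_i$. The matrix with rows $a_p(z_i)$, $p\in\mathcal O$, is $1+O(\beta)$ by \eqref{eq:irr} and \eqref{eq:irr0}. This proves (a).

On $|z|=\rho$ we have $\|z(1-D(z))^{-1}\|\le\rho/(\frac34\rho-1)\le2$. Extract the coefficient of $z^t$ in \eqref{eq:renewal} and move the contour to this circle. The poles contribute
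\[
\sum_ia_{N,i}(\ell,k)\overline{a_{N,i}(\ell',k)}\,z_i^{-t},
\]
and the circle contributes at most $C^{|\ell|+|\ell'|}\rho^{-t}$. Multiplying by $\beta^{4t}$ proves (b).

\medskip\noindent\textbf{The gap.}
The function $G_N(t,0;\ell,\ell')$ is the average of $\widehat G_N$ over $k$. For small $\beta_0$, the error in (b) decays strictly faster than $e^{-t\max_kE_{N,1}}$. Thus (b) gives $m_N\ge\min_kE_{N,1}$. Conversely, (a) and (b) give
\[
\sum_{p\in\mathcal O}G_N(t,0;p,p)\ge\frac12\int e^{-tE_{N,1}(k)}\frac{dk}{(2\pi)^{d-1}}-C(C\beta)^{5t}.
\]
Since $E_{N,1}$ is continuous, this proves (c). The last claim of (d) follows. \qed

\section{Proof of the uniform coefficient bounds}\label{sec:bound}

We work on a finite simple bipartite graph with edge set $E$, and we allow a complex coupling $t_\gamma$ for each of finitely many loops $\gamma$. Let $n_e(\gamma)$ count the passages of $\gamma$ through $e^{\pm1}$, and put
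\[
\|t\|_a=\max_e\sum_\gamma|t_\gamma|\,n_e(\gamma)\,a^{|\gamma|},\qquad V=N\sum_\gamma t_\gamma\Tr U_\gamma.
\]
Write $\langle F\rangle=\int Fe^VdU\big/\int e^VdU$ and $\Phi_N(\ell)=\langle\tr U_\ell\rangle$.

Let $(T_a)$ be a basis of $\mathfrak{su}(N)$ with $-N\Tr(T_aT_b)=\delta_{ab}$. It satisfies
\begin{equation}\label{eq:fierz}
\sum_a(T_a)_{ij}(T_a)_{kl}=-N^{-1}\delta_{il}\delta_{jk}+N^{-2}\delta_{ij}\delta_{kl}.
\end{equation}
For traceless $X$, let $L_e^X$ be the derivative at $y=0$ along $U_e\mapsto e^{yX}U_e$.

\subsection{An a priori bound at complex coupling}\label{sec:complex}

The next lemma is an auxiliary estimate. Its proof combines the positive curvature of $\SU(N)$, exploited for real couplings in \cite{SZZ23}, with a tensor maximum principle in the style of Hamilton \cite{Ham86}. For related questions and results on unitary integrals with complex parameters, see \cite{CGM09,Nov22}.

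\begin{lem}\label{lem:complex}
If $\|t\|_2\le\frac1{25}$, then $\int e^VdU\ne0$ and $|\Phi_N(\ell)|\le2^{|\ell|}$ for every loop $\ell$.
\end{lem}

\begin{proof}
Extend $V$ holomorphically to $\mathrm{SL}_N(\mathbb C)^E$. Using operator norms, let
\[
\Omega(r)=\{Z:\ \|Z_e\|,\|Z_e^{-1}\|\le e^r\text{ for all }e\}.
\]
For $r\ge0$ this set is compact, is invariant under left multiplication by $\SU(N)^E$, and is connected by piecewise smooth paths (use the polar decomposition).

Let $\Delta=\sum_{e,a}(L_e^{T_a})^2$ and $f=e^{\tau\Delta}e^V$. The function $f$ is an average of left translates of $e^V$ against the heat kernel of $\SU(N)^E$, so it is holomorphic in $Z$. Where $f\ne0$, define traceless matrices $u_e$ by
\[
L_e^Xf=f\,N\Tr(Xu_e).
\]
If $h$ is another solution of the heat equation, then $w=h/f$ satisfies
\begin{equation}\label{eq:drift}
\partial_\tau w=\Delta w-2\sum_eL_e^{u_e}w.
\end{equation}
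Since $\Delta$ commutes with each $L_e^X$, this applies to the entries of $u_e$.

Put $b(\tau)=\frac1{12}e^{-\tau/4}$ and $r(\tau)=\log2-2\int_0^\tau b$. Note that $r(\tau)>0$ for all $\tau$. We claim that
\begin{equation}\label{eq:claim}
f\ne0\quad\text{and}\quad\max_e\|u_e\|<b(\tau)\qquad\text{on }\Omega(r(\tau)),\text{ for all }\tau\ge0.
\end{equation}
At $\tau=0$, the matrix $u_e$ is a sum, over passages of loops $\gamma$ through $e^{\pm1}$, of $\pm t_\gamma$ times the traceless part of a holonomy of $\gamma$. Hence $\|u_e\|\le2\|t\|_2<\frac1{12}$.

Suppose that \eqref{eq:claim} fails. By compactness there is a first time $\tau>0$ at which it does. By continuity, the derivatives of $f$ are bounded by a constant times $|f|$ on $\Omega(r(\tau))$. If $f$ had a zero there, Gronwall's inequality would make it vanish on $\SU(N)^E$. This is impossible, because $e^{\tau\Delta}$ is injective.

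So $\max_e\|u_e\|\le b(\tau)$ on $\Omega(r(\tau))$, with equality at some point $Z$ and some edge $e$. Choose unit vectors $\xi,\eta$ such that $w=\re\,\xi^*u_e\eta$ equals $b(\tau)$ at $(\tau,Z)$. We estimate $\Delta w$ at this point in two ways.

\medskip\noindent\textbf{Step 1: moving backward in time.}
Freeze the matrices $u_{e'}$ at their values at $(\tau,Z)$. For small $y\ge0$, the point $(e^{-2yu_{e'}}Z_{e'})_{e'}$ lies in $\Omega(r(\tau-y))$, because $r(\tau)+2yb(\tau)\le r(\tau-y)$. At this point and at time $\tau-y$ we thus have $w\le b(\tau-y)$, with equality at $y=0$. Differentiate in $y$ and use \eqref{eq:drift}. The drift terms cancel, and we obtain
\begin{equation}\label{eq:back}
-\Delta w\le-b'(\tau)=b(\tau)/4.
\end{equation}

\noindent\textbf{Step 2: moving along the compact group.}
For $e'\ne e$, the part of $\Delta w$ belonging to $e'$ is nonpositive, since $w$ is maximal at $Z$. For the edge $e$, write $u=u_e$ and $L_a=L_e^{T_a}$. The function
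\[
y\mapsto\re\,\xi^*e^{-yT_a/2}\,u(e^{yT_a}Z_e)\,e^{yT_a/2}\eta
\]
is maximal at $y=0$. Summing its second derivatives over $a$ gives
\begin{equation}\label{eq:second}
\re\,\xi^*\sum_a\Big(L_a^2u-[T_a,L_au]+\tfrac14[T_a,[T_a,u]]\Big)\eta\le0,
\end{equation}
where brackets now denote commutators.

By \eqref{eq:fierz}, $\sum_a[T_a,[T_a,u]]=-2u$. Locally $u=-\sum_{a'}(L_{a'}\log f)T_{a'}$, and $[L_e^X,L_e^Y]=-L_e^{[X,Y]}$. Therefore
\[
\sum_a[T_a,L_au]=\frac12\sum_{a,a'}[T_a,T_{a'}]\,N\Tr\big([T_a,T_{a'}]u\big)=\frac12\sum_a[T_a,[T_a,u]]=-u.
\]
So \eqref{eq:second} says that $\sum_aL_a^2w\le-w/2$. Altogether $-\Delta w\ge b(\tau)/2$, which contradicts \eqref{eq:back}. This proves \eqref{eq:claim}.

\medskip\noindent\textbf{Step 3: conclusion.}
On $\SU(N)^E$ we have
\[
\partial_\tau\log|f|=\Delta\log|f|+\re\sum_{e,a}(L_e^{T_a}f/f)^2.
\]
By \eqref{eq:claim} the last term is integrable in $\tau$, so $\int\log|f|\,dU$ stays bounded. Since $f$ converges uniformly to $\int e^VdU$, this integral is nonzero.

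Finally let $w=e^{\tau\Delta}(e^V\tr Z_\ell)/f$, and fix $\delta>0$. Initially $|w|\le2^{|\ell|}$ on $\Omega(r(0))$. Suppose that $|w|$ first reaches $2^{|\ell|}+\delta(1+\tau)$ at a point of $\Omega(r(\tau))$. Multiply $w$ by a phase to make it positive there. The argument of Step 1 gives $-\Delta\re w\le-\delta$, whereas maximality gives $\Delta\re w\le0$. This is a contradiction. Letting $\delta\to0$ and then $\tau\to\infty$ yields $|\Phi_N(\ell)|\le2^{|\ell|}$.
\end{proof}

\subsection{Peeling at a marked edge}

We next compare different values of $N$ by a contraction argument for the loop equation, as in \cite{CGM09,Cha19,BCS24}.

\begin{lem}\label{lem:rate}
If $\|t\|_4\le\frac1{50}$ and $N'\ge N$, then $|\Phi_N(\ell)-\Phi_{N'}(\ell)|\le C\,4^{|\ell|}N^{-2}$ for every loop $\ell$.
\end{lem}

\begin{proof}
Let $\ell$ be a nonempty loop of length $n$ without backtracks, rooted at a marked edge $e$. Invariance of Haar measure gives $\sum_a\int L_e^{T_a}\big(\tr(T_aU_\ell)e^V\big)dU=0$. Expanding with \eqref{eq:fierz}, we get the master loop equation
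\begin{equation}\label{eq:mle}
\Phi_N(\ell)=-\sum_{\text{splittings}}\epsilon\,\langle\tr U_{\ell_1}\tr U_{\ell_2}\rangle-\sum_{\text{mergers}}\epsilon\,t_\gamma\langle\tr U_{\ell\gamma}-\tr U_\ell\tr U_\gamma\rangle+\frac{\nu}{N^2}\Phi_N(\ell),
\end{equation}
where $\nu$ is the flux of $\ell$ through $e$.

For nonempty loops $\ell_1,\ell_2$ we have
\[
\langle\tr U_{\ell_1}\tr U_{\ell_2}\rangle-\Phi_N(\ell_1)\Phi_N(\ell_2)=N^{-2}\,\partial\Phi_N(\ell_1)/\partial t_{\ell_2}.
\]
Apply Lemma \ref{lem:complex} and Cauchy's estimate on the circle of radius $(50|\ell_2|2^{|\ell_2|})^{-1}$. The right-hand side is then at most $50|\ell_2|\,2^{|\ell_1|+|\ell_2|}N^{-2}$ in modulus. So we may factorize all expectations in \eqref{eq:mle} and drop its last term, at a total cost of at most
\[
(50n^2+2n)\,2^nN^{-2}\le C\,4^nN^{-2}.
\]
The resulting equation does not involve $N$.

Let $\delta=\sup_\ell4^{-|\ell|}|\Phi_N(\ell)-\Phi_{N'}(\ell)|$, which is finite by Lemma \ref{lem:complex}. Subtract the factorized equations for $N$ and $N'$.

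There is at most one splitting for each distance $j$ from the marked edge along $\ell$. Its two loops have lengths at most $j$ and $n-j$. Both lengths are at least $4$, because $\ell$ has no backtracks and the graph is simple and bipartite. The splittings therefore contribute at most
\[
\delta\sum_{j=4}^{n-4}\big(4^j2^{n-j}+2^j4^{n-j}\big)\le\tfrac14\delta\,4^n.
\]
The mergers contribute at most $3\delta\,4^n\|t\|_4\le\frac3{50}\delta\,4^n$. Erasing backtracks only shortens a loop, and $\Phi_N(\emptyset)=1$ for all $N$. Hence $\delta\le\frac13\delta+CN^{-2}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:bound}}

Write $s=(\ell_1,\dots,\ell_n)$. Give the loops $\ell_2,\dots,\ell_n$ couplings $y_2,\dots,y_n$, and give each plaquette of a finite set containing the support of $K$ a coupling $\beta_p$. Couplings of coinciding loops are added. Then $\phi_N^K(s)$ is the coefficient of $y_2\cdots y_n\prod_p\beta_p^{K(p)}$ in $\Phi_N(\ell_1)$.

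Each edge lies in $4(d-1)$ plaquettes. Hence $\|t\|_4\le\frac1{50}$ on the polydisc
\[
|y_i|\le\frac1{100\,r\,4^{|\ell_i|}},\qquad|\beta_p|\le\frac1{100\cdot4^5(d-1)}.
\]
By Lemmas \ref{lem:complex} and \ref{lem:rate}, $\Phi_N(\ell_1)$ is holomorphic there, and $\Phi(\ell_1)\prec C4^{|\ell_1|}$. Cauchy's estimate gives the existence of $\phi_\infty^K(s)$ and the claimed bound. Holomorphy also gives the statement about Taylor series.

It remains to identify the limit for a single loop. Take couplings on plaquettes only, and let $N\to\infty$ in the factorized form of \eqref{eq:mle}. The one term with no counterpart in \eqref{eq:bcs} is $\Phi_\infty(\ell)\sum\epsilon\,\beta_p\Phi_\infty(p)$.

For $K\neq0$, the coefficient of $\prod_p\beta_p^{K(p)}$ in $\sum\epsilon\,\beta_p\Phi_N(p)$ equals $[K]/K!$ times the flux of $K$ through $e$. For $N>|K|$ this is zero, by Lemma \ref{lem:peel}(a). So the extra term vanishes, and the numbers $\phi_\infty^K(\ell)$ satisfy \eqref{eq:bcs} for loops without backtracks. They are also invariant under backtrack erasure, and $\phi_\infty^K(\emptyset)=\mathbf 1_{K=0}$. The induction in Section \ref{sec:planar} gives $\phi_\infty^K(\ell)=w^K(\ell)$. \qed

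\end{document}
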